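\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=25mm, right=25mm]{geometry}
\newtheorem{Thm}{\bf Theorem}[subsection]
\newtheorem{Lem}[Thm]{\bf Lemma}
\newtheorem{Cor}[Thm]{\bf Corollary}
\newtheorem{Pro}[Thm]{\bf Proposition}
\newtheorem{Main}{\bf Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\mathbin{\bar{\otimes}}}

\begin{document}
\title{\bf Dense Exact $\bf C^*$-subalgebras of Weakly Exact von Neumann Algebras and Condition (AO)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kirchberg showed that a von Neumann algebra with a $\sigma$-weakly dense exact $C^*$-subalgebra is weakly exact. We prove the converse for von Neumann algebras generated by at most $\aleph_1$ elements, in particular for those with separable predual. This answers a question of Ozawa. The bound is optimal: we construct an injective $\rm II_1$ factor generated by $\aleph_2$ elements in which no $\sigma$-weakly dense $C^*$-subalgebra is even locally reflexive. Finally, we prove that every biexact von Neumann algebra with separable predual satisfies the strong condition (AO), which is the converse of a theorem of Ding and Peterson.
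\end{abstract}

\section{\bf Introduction}

Kirchberg \cite{Ki1} proposed weak exactness as the von Neumann algebraic counterpart of exactness. He showed that a von Neumann algebra has this property as soon as it contains a $\sigma$-weakly dense exact $C^*$-algebra. Following Isono \cite{Is1}, we call such a von Neumann algebra \emph{semiexact}. Ozawa \cite{Oz2} proved that a von Neumann algebra $M$ with separable predual is weakly exact if and only if $\id_M$ factors through $S^{**}$ by normal u.c.p.\ maps for some exact operator system $S$. He asked whether $S$ can be taken to be an exact $C^*$-algebra and the map $S^{**}\to M$ a $*$-homomorphism. This amounts to asking whether $M$ is semiexact.

Later work enlarged the supply of weakly exact algebras. Isono defined weak exactness of a $C^*$-algebra $A$ \emph{in} a von Neumann algebra $M$. His main theorem \cite[Corollary 3.1.5]{Is1} says that, if $M_*$ is separable and some $\sigma$-weakly dense $A$ is weakly exact in $M$, then $M$ is weakly exact. Ding and Peterson \cite{DP} characterized Isono's condition by a weak form of nuclear embeddability and treated free products, and Toyosawa \cite{To} treated amalgamated free products. These arguments do not produce exact $C^*$-subalgebras, and to our knowledge Ozawa's question has remained open.

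The difficulty is that exactness is a norm condition on all polynomials in a set of generators, while the approximations given by weak exactness converge only strongly and are not multiplicative. We overcome it and obtain the following theorem, which strengthens the conclusion of Isono's theorem from weak exactness to semiexactness.

\begin{Main}[Theorem \ref{local} and Corollary \ref{aleph1}]\label{A}
Let $M$ be a von Neumann algebra generated by at most $\aleph_1$ elements. Then $M$ is weakly exact if and only if it contains a $\sigma$-weakly dense exact $C^*$-subalgebra. If $M$ is weakly exact and $M_*$ is separable, this subalgebra can be chosen to be separable and to contain any given separable exact $C^*$-subalgebra of $M$.
\end{Main}

The restriction on the number of generators cannot be relaxed, even for injective factors. No set theoretic hypothesis is needed for this.

\begin{Main}[Theorem \ref{counter}]\label{B}
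There is an injective, hence weakly exact, $\rm II_1$ factor generated by $\aleph_2$ elements which has no $\sigma$-weakly dense locally reflexive $C^*$-subalgebra. In particular, it is not semiexact.
\end{Main}

In the last section we turn to Ozawa's condition (AO) \cite{Oz1} and its two strengthenings, condition $\rm(AO)^+$ \cite{Is2} and the strong condition (AO) \cite{HI}. Each of them asks for a suitable dense $C^*$-subalgebra. Ding and Peterson \cite{DP} introduced biexactness, which refers to no such subalgebra, and proved that both strengthenings imply it. We prove the converse.

\begin{Main}[Theorem \ref{AO}]\label{C}
A von Neumann algebra with separable predual is biexact if and only if it satisfies the strong condition $\rm(AO)$. In this case it also satisfies $\rm(AO)^+$ and $\rm(AO)$.
\end{Main}

To prove Theorem \ref{A}, we repeatedly multiply the generators by positive contractions which are strongly close to $1$, almost commute with the generators in norm, and make the approximation errors small in norm. Up to small errors, each multiplication acts on the cone over $M$ by a map that factors through a subspace of a matrix algebra. The limit of the cones is then exact, and evaluation at an endpoint gives the desired subalgebra.

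Several ingredients come from earlier work. Direct limits of subspaces of matrix algebras are used in \cite{Oz2} and \cite{Is1}. Cutting down to obtain norm estimates is the idea behind the Egorov type lemma in \cite[Section 3]{DP}, and the passage to a corner of $\B(H)^{**}$ in Lemma \ref{theta} follows \cite{DKP} and \cite{DP}. Quasicentral approximate units are combined with cones in \cite{CH} and \cite{Vo2}. The obstruction in Theorem \ref{B} goes back to Wassermann \cite{Wa}. A similar change of behavior between $\aleph_1$ and $\aleph_2$ was found by Farah and Katsura \cite{FK} for AF algebras.

\medskip
\noindent{\bf Notation}

We write $\odot$ and $\otimes$ for the algebraic and minimal tensor products. The abbreviations c.c., c.c.p.\ and u.c.p.\ mean completely contractive, contractive completely positive and unital completely positive. For a $C^*$-algebra $D$, we put $D_\infty:=\ell^\infty(\mathbb N,D)/c_0(\mathbb N,D)$ and denote the class of a sequence by square brackets. The norm of the image of $x\in\B(H)$ in $\B(H)/\K(H)$ is $\|x\|_\ess$. Our general reference is \cite{BO}.

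\section{\bf Preliminaries}

\subsection{\bf Exactness and weak exactness}

An operator space is \emph{exact} if for every finite dimensional subspace $E$ and every $\eps>0$ there is an injective c.c.\ map $\alpha\colon E\to\M_n$ whose inverse on $\alpha(E)$ has cb-norm at most $1+\eps$. For $C^*$-algebras this is the usual notion \cite{Ki2}, \cite{Pi}. Exactness of $C^*$-algebras passes to subalgebras, closures of increasing unions and quotients \cite{Ki2}. An exact operator space $S$ is \emph{locally reflexive}: every c.c.\ map from a finite dimensional operator space into $S^{**}$ is a point-weak$^*$ limit of c.c.\ maps into $S$ \cite[Corollary 4.8]{EOR}.

We call a map $T\colon E\to X$ between operator spaces \emph{subfactorable} if $T=\beta\circ\alpha$ for some c.c.\ maps $\alpha\colon E\to\M_n$ and $\beta\colon\alpha(E)\to X$. The following characterization holds without any separability assumption and may be taken as the definition of weak exactness.

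\begin{Thm}[{\cite[Theorem 2]{Oz2}}]\label{ozawa}
A von Neumann algebra $M$ is weakly exact if and only if for every finite dimensional operator system $E\subset M$ there are nets of u.c.p.\ maps $\phi_i\colon E\to\M_{n(i)}$ and $\psi_i\colon\phi_i(E)\to M$ such that $\psi_i\phi_i(x)\to x$ $\sigma$-strongly for all $x\in E$.
\end{Thm}

The convergence is automatically $\sigma$-strong$^*$, and a sequence suffices when $M$ is $\sigma$-finite. Injective von Neumann algebras are weakly exact. Weak exactness passes to corners and to ranges of normal conditional expectations.

\subsection{\bf Direct limits}

Let $D$ be a $C^*$-algebra, $F_j\subset D$ be finite dimensional subspaces, and $T_j\colon F_j\to F_{j+1}$ be subfactorable maps. A \emph{thread} is a sequence $(f_j)$ in $D$ with $f_j\in F_j$ and $f_{j+1}=T_jf_j$ for all large $j$. Let $X\subset D_\infty$ be the closure of the space of classes of threads. The exactness of $X$ is known (see \cite{Oz2} and \cite[Subsection 2.3]{Is1}). We give a proof because we also need a lifting statement.

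\begin{Lem}\label{limit}
\begin{itemize}
\item[$(1)$] If $f_j\in F_j$ for all $j\geq i$ and $\sum_{j\geq i}\|T_jf_j-f_{j+1}\|<\infty$, then $[(f_j)]\in X$.
\item[$(2)$] For every finite dimensional $F\subset X$ and $\eps>0$, there is a subfactorable map $s\colon F\to\ell^\infty(\mathbb N,D)$ with $\|[s(x)]-x\|\leq\eps\|x\|$ for $x\in F$. In particular, $X$ is exact.
\end{itemize}
\end{Lem}
\begin{proof}
(1) The thread starting from $f_m$ stays within $\sum_{j\geq m}\|T_jf_j-f_{j+1}\|$ of $(f_j)_{j\geq m}$.

(2) Write $T_j=\beta_j\alpha_j$ with $\alpha_j\colon F_j\to\M_{n_j}$, and put
\[
S_m:=\Big\{(z_j)\in\prod_j\M_{n_j}\ \Big|\ z_j\in\alpha_j(F_j)\text{ and }z_{j+1}=\alpha_{j+1}\beta_j(z_j)\text{ for }j\geq m\Big\}.
\]
The spaces $S_m$ increase, and $S_m$ embeds completely isometrically in $\bigoplus_{j\leq m}\M_{n_j}$. Hence the closure $S$ of their union is exact, and so locally reflexive. It contains the ideal $I:=\bigoplus_j\M_{n_j}$. Let $Q\colon S\to S/I$ be the quotient map. The formulas
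\[
\alpha[(f_j)]:=Q((\alpha_jf_j)_j),\qquad \beta Q((z_j)):=[(\beta_{j-1}z_{j-1})_j],
\]
read for threads, for elements of $\bigcup_mS_m$, and for large $j$, define c.c.\ maps $\alpha\colon X\to S/I$ and $\beta\colon S/I\to X$ with $\beta\alpha=\id_X$.

Let $e$ be the unit of $I^{**}\subset(\prod_j\M_{n_j})^{**}$. Then $Q(z)\mapsto z-ez$ is a c.c.\ map $S/I\to S^{**}$ whose composition with $Q^{**}$ is the canonical inclusion. By local reflexivity there are c.c.\ maps $\gamma_i\colon F\to S$ with $Q\gamma_i\to\alpha|_F$ point-weakly. After a convex combination, a small perturbation and a rescaling, we get a c.c.\ map $\gamma\colon F\to S_m$, for some $m$, with $\|Q\gamma-\alpha|_F\|\leq\eps$. Put $s(x)_j:=\beta_{j-1}(\gamma(x)_{j-1})$ for $j>m$ and $s(x)_j:=0$ otherwise. This map is subfactorable, and $[s(x)]=\beta Q\gamma(x)$ is within $\eps\|x\|$ of $x$.

Finally, the subfactorable map $x\mapsto[s(x)]$ is within $\eps\dim F$ of the inclusion of $F$ in cb-norm. As $\eps$ is arbitrary, $F$ is exact.
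\end{proof}

\section{\bf Dense Exact $C^*$-subalgebras}

In the first two subsections, $M\subset\B(H)$ is a weakly exact von Neumann algebra with a faithful normal state $\omega$. The unit ball of $M$ is complete for the norm $\|x\|_\sharp:=\omega(x^*x+xx^*)^{1/2}$, which induces the $\sigma$-strong$^*$ topology on it.

\subsection{\bf Quasicentral cut-offs and cones}

Let $\mathcal N\subset\ell^\infty(\mathbb N,M)$ be the $C^*$-algebra of bounded sequences which converge to $0$ $\sigma$-strongly$^*$. Parts (2) and (3) of the next lemma are used only in Section \ref{secAO}.

\begin{Lem}\label{cut}
Let $E\subset M$ be a finite dimensional operator system.
\begin{itemize}
\item[$(1)$] There are positive contractions $h_n\in M$ and subfactorable maps $S_n\colon E\to M$ such that $h_n\to1$ $\sigma$-strongly and
\[
\|[h_n,x]\|\to0,\qquad\|h_n(S_n(x)-x)\|\to0\qquad(x\in E).
\]
\item[$(2)$] Given $d=(d_k)\in\mathcal N$, we can arrange in addition that $\|h_nd_{k(n)}\|\to0$ for some $k(n)\to\infty$.
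\item[$(3)$] If $M$ is diffuse and $x_0\in M$ and $t\in[0,1]$ are given, we can further arrange that there are unit vectors $\xi_n\in H$ with $\|(h_n-t)\xi_n\|\to0$ and $\|x_0\xi_n\|\to\|x_0\|$.
\end{itemize}
\end{Lem}
\begin{proof}
It suffices to meet each requirement up to a given $\eps>0$, on a fixed basis of $E$. By Theorem \ref{ozawa} there are subfactorable maps $S'_k\colon E\to M$ with $(S'_k(x)-x)_k\in\mathcal N$ for $x\in E$. Identify $M$ with the constant sequences. Then $\mathcal N$ is a closed ideal of the $C^*$-algebra $M+\mathcal N$, so it has an approximate unit which is quasicentral for $M$ \cite{Ar}. Choose a member $e=(e_k)$ of it such that
\begin{equation}\label{qc}
\|[e,x]\|<\eps,\qquad\|(1-e)(S'_k(x)-x)_k\|<\eps,\qquad\|(1-e)d\|<\eps
\end{equation}
for $x$ in the basis. Since $e_k\to0$ $\sigma$-strongly, the pair $(1-e_k,S'_k)$ satisfies (1) and (2) up to $\eps$ for all large $k$.

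For (3), let $p\neq0$ be the spectral projection of $|x_0|$ for $[\|x_0\|-\eps,\|x_0\|]$. Since $\omega(pe_k^2p)\to0$, the bottom of the spectrum of $pe_k^2p$ in $pMp$ tends to $0$. As $M$ is diffuse, there are nonzero projections $r_k\leq p$ with $\|e_kr_k\|\to0$ and $\omega(r_k)\to0$. Then $r:=(r_k)\in\mathcal N$. Choose a second member $e'$ of the approximate unit which satisfies \eqref{qc} and $\|(1-e')r\|<\eps$. For large $k$, the pair consisting of
\[
h:=t(1-e_k)+(1-t)(1-e'_k)
\]
and $S'_k$ still satisfies (1) and (2) up to $\eps$. A unit vector $\xi\in r_kH$ satisfies $\|(h-t)\xi\|\leq\|e_kr_k\|+\eps$ and $\|x_0\xi\|\geq\|x_0\|-\eps$.
\end{proof}

Fix an exact $C^*$-subalgebra $B\subset M$ containing $1$, and put
\[
D:=\{f\in C([0,1],M)\mid f(0)\in B\}.
\]
For $N\in\mathbb N$, let $g_0,\dots,g_N$ be the piecewise linear partition of unity on $[0,1]$ with $g_k(l/N)=\delta_{k,l}$. For a positive contraction $h\in M$, define
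\begin{equation}\label{Theta}
G_k(t):=g_k(th)^{1/2},\qquad\Theta_{h,N}(f):=\sum_{k=0}^NG_k\,f(k/N)\,G_k\qquad(f\in D).
\end{equation}
We have $\sum_kG_k^2=1$ and $G_k(0)=\delta_{k,0}$, so $\Theta_{h,N}$ is a u.c.p.\ map from $D$ to $D$. It is a substitute for the expression $f(th)$.

\begin{Lem}\label{cone}
Let $F\subset D$ be finite dimensional, and let $E\subset M$ be a finite dimensional operator system containing $f(k/N)$ for all $f\in F$ and $0\leq k\leq N$. Let $(h_n,S_n)$ be as in Lemma \ref{cut}$(1)$, and put $\Theta^{(n)}:=\Theta_{h_n,N}$.
\begin{itemize}
\item[$(1)$] There are subfactorable maps $T^{(n)}\colon F\to D$ with $\|T^{(n)}-\Theta^{(n)}|_F\|\to0$.
\item[$(2)$] If $f\in F$ has the form $f(t)=t^mx$ with $m\geq0$ and $\|x\|\leq1$, then
\[
\limsup_n\sup_t\|\Theta^{(n)}(f)(t)-t^mh_n^mx\|\leq m/N.
\]
\end{itemize}
\end{Lem}
\begin{proof}
(1) With $G_k$ defined from $h_n$, put
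\[
T^{(n)}(f):=(1-\tfrac1n)G_0f(0)G_0+\sum_{k=1}^NG_kS_n(f(k/N))G_k.
\]
Its value at $0$ is $(1-\frac1n)f(0)\in B$. Since $B$ is exact, $(1-\frac1n)\id$ is subfactorable on the finite dimensional space $\{f(0)\mid f\in F\}$. Taking the direct sum of this factorization and $N$ copies of the factorization of $S_n$, and using $\sum_kG_k^2=1$, we see that $T^{(n)}$ is subfactorable. For $k\geq1$, the function $g_k^{1/2}$ is a uniform limit of polynomials without constant term. Hence $\|G_k(S_n(x)-x)\|\to0$ for $x\in E$, and (1) follows.

(2) We have $x=f(1)\in E$, so $\|[G_k,x]\|\to0$ by polynomial approximation. Thus $\Theta^{(n)}(f)(t)-\sum_k(k/N)^mg_k(th_n)x\to0$ uniformly in $t$. It remains to note that $|\sum_k(k/N)^mg_k(s)-s^m|\leq m/N$ on $[0,1]$.
\end{proof}

\subsection{\bf The construction}

\begin{Thm}\label{local}
Let $M$ be a $\sigma$-finite weakly exact von Neumann algebra, $B\subset M$ be a separable exact $C^*$-subalgebra, and $\mathcal X\subset M$ be a countable set. Then there is a separable exact $C^*$-subalgebra $A\subset M$ which contains $B$ and whose $\sigma$-weak closure contains $\mathcal X$.
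\end{Thm}
\begin{proof}
We may assume that $1\in B$ and that $\mathcal X$ is a nonempty set of contractions. List $\mathcal X$ as $(x_k)_{k\geq1}$, with every element occurring infinitely often. Let $(b_k)$ be dense in the unit ball of $B$.

Let $P$ be the free unital $*$-algebra on letters $\mathbf b_k,\mathbf y_k$ $(k\geq1)$. A \emph{word} is a possibly empty product of letters and their adjoints. Its \emph{degree} is the number of its factors of the form $\mathbf y_k$ or $\mathbf y_k^*$. Let $W_j$ be the finite set of words of length at most $j$ involving only indices $k\leq j$, and let $P_j$ be its span.

We construct unital $*$-homomorphisms $\pi_j\colon P\to M$ which send $\mathbf b_k$ to $b_k$ and each $\mathbf y_k$ to a contraction. Such a map determines a $*$-homomorphism $\rho_j\colon P\to D$ by
\[
\rho_j(w)(t):=t^{\deg w}\pi_j(w)\qquad(w\text{ a word}).
\]
Start with $\pi_1(\mathbf y_k):=x_k$ and $F_1:=\rho_1(P_1)$. Suppose that $\pi_j$ and a finite dimensional space $F_j\subset D$ containing $\rho_j(P_j)$ are given. Put $N_j:=j2^{j+1}$. For a positive contraction $h\in M$, to be chosen below, set
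\[
\pi_{j+1}(\mathbf y_k):=\begin{cases}h\,\pi_j(\mathbf y_k)&(k\leq j),\\ x_k&(k>j),\end{cases}
\qquad\Theta_j:=\Theta_{h,N_j}.
\]
We claim that $h$ and a subfactorable map $T_j\colon F_j\to D$ can be chosen so that
\begin{itemize}
\item[(a)] $\|\pi_{j+1}(\mathbf y_k)-\pi_j(\mathbf y_k)\|_\sharp\leq2^{-j}$ for $k\leq j$;
\item[(b)] $\|\Theta_j\rho_j(w)-\rho_{j+1}(w)\|\leq2^{-j}$ for $w\in W_j$;
\item[(c)] $\|T_j-\Theta_j|_{F_j}\|\leq2^{-j}$.
\end{itemize}
Apply Lemma \ref{cone} with $F=F_j$ and $N=N_j$, and try $h=h_n$. The space $E$ contains $\pi_j(w)=\rho_j(w)(1)$ for all $w\in W_j$. So $h_n$ asymptotically commutes with the images of the letters involved, and
\begin{equation}\label{words}
\|\pi_{j+1}(w)-h_n^{\deg w}\pi_j(w)\|\to0\qquad(w\in W_j,\ n\to\infty).
\end{equation}
Since $\deg w/N_j\leq2^{-j-1}$, Lemma \ref{cone}(2) gives (b) for all large $n$. Lemma \ref{cone}(1) gives (c), and the convergence $h_n\to1$ gives (a), again for all large $n$. Fix such an $n$ and put $F_{j+1}:=\rho_{j+1}(P_{j+1})+T_j(F_j)$. This completes the induction.

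By (a), each sequence $(\pi_j(\mathbf y_k))_j$ converges $\sigma$-strongly$^*$. Hence $\pi(a):=\lim_j\pi_j(a)$ exists for every $a\in P$ and defines a $*$-homomorphism $\pi\colon P\to M$. Let $A$ be the norm closure of $\pi(P)$. It is separable and contains $B$. Since $\pi_k(\mathbf y_k)=x_k$, we have $\|\pi(\mathbf y_k)-x_k\|_\sharp\leq2^{1-k}$. Every element of $\mathcal X$ is listed infinitely often, so it lies in the $\sigma$-weak closure of $A$.

To prove exactness, consider the $*$-homomorphism
\[
\rho\colon P\to D_\infty,\qquad\rho(a):=[(\rho_j(a))_j],
\]
and let $\widetilde A$ be the closure of its range. By (b) and (c), we have $\|T_j\rho_j(w)-\rho_{j+1}(w)\|\leq2^{1-j}$ whenever $w\in W_j$. By Lemma \ref{limit}, $\widetilde A$ is contained in the exact operator space $X$ associated with $(F_j,T_j)$. So $\widetilde A$ is an exact $C^*$-algebra. Moreover,
\[
\|\pi(a)\|\leq\liminf_j\|\rho_j(a)(1)\|\leq\|\rho(a)\|\qquad(a\in P).
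\]
Thus $A$ is a quotient of $\widetilde A$, and is exact.
\end{proof}

\subsection{\bf Semiexactness}

\begin{Cor}\label{aleph1}
A weakly exact von Neumann algebra $M$ generated by at most $\aleph_1$ elements is semiexact.
\end{Cor}
\begin{proof}
There is a $\sigma$-weakly dense family $(x_\alpha)_{\alpha<\omega_1}$ in $M$. Assume first that $M$ is $\sigma$-finite. We choose an increasing family $(A_\alpha)_{\alpha<\omega_1}$ of separable exact $C^*$-subalgebras by transfinite recursion. At stage $\alpha$, the norm closure $B$ of $\bigcup_{\beta<\alpha}A_\beta$ is separable and exact. Theorem \ref{local} gives $A_\alpha\supset B$ whose $\sigma$-weak closure contains $x_\alpha$. Then $\bigcup_\alpha A_\alpha$ is exact and $\sigma$-weakly dense.

In general, the comparison theory of projections gives $M\simeq\prod_i(p_iMp_i\vt\B(H_i))$ for some $\sigma$-finite projections $p_i\in M$. Each $p_iMp_i$ is weakly exact and has the dense family $(p_ix_\alpha p_i)_\alpha$, so it has a dense exact $C^*$-subalgebra $A_i$. The $c_0$-direct sum of the algebras $A_i\otimes\K(H_i)$ is exact and $\sigma$-weakly dense in $M$.
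\end{proof}

Together with Kirchberg's implication, this proves Theorem \ref{A}. In particular, the notions of \cite{Is1} all coincide when the predual is separable.

\begin{Cor}
For a von Neumann algebra $M$ with separable predual, the following are equivalent.
\begin{itemize}
\item[$(1)$] Some $\sigma$-weakly dense $C^*$-subalgebra is weakly exact in $M$ in the sense of \cite{Is1}.
\item[$(2)$] $M$ is weakly exact.
\item[$(3)$] $M$ is weakly semiexact, that is, it is the range of a normal conditional expectation on a semiexact von Neumann algebra.
\item[$(4)$] $M$ is semiexact.
\item[$(5)$] There are a unital exact $C^*$-algebra $A$, a normal u.c.p.\ map $\phi\colon M\to A^{**}$ and a normal $*$-homomorphism $\psi\colon A^{**}\to M$ with $\psi\phi=\id_M$.
\end{itemize}
\end{Cor}
\begin{proof}
The implications $(4)\Rightarrow(1),(3)$ and $(5)\Rightarrow(4)$ are immediate. We have $(1)\Rightarrow(2)$ by \cite[Corollary 3.1.5]{Is1}, $(3)\Rightarrow(2)$ by Kirchberg's implication, and $(2)\Rightarrow(4)$ by Theorem \ref{local}. For $(4)\Rightarrow(5)$, take $A\subset M$ unital, dense and exact. Identify $M$ with $A^{**}z$ for a central projection $z$, and put $\psi(x):=xz$ and $\phi(x):=xz+\omega(x)(1-z)$ for a normal state $\omega$.
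\end{proof}

Consequently, among von Neumann algebras with separable predual, semiexactness has all the permanence properties of weak exactness. For example, it is stable under increasing unions and crossed products by exact groups \cite{Is1}, and under amalgamated free products \cite{To}.

\section{\bf An Injective Factor Which Is Not Semiexact}

We use the following facts about amenable traces on a unital $C^*$-algebra $A_0$.
\begin{itemize}
\item A trace whose GNS von Neumann algebra is injective is amenable, and the set of amenable traces is weak$^*$ closed \cite[Chapter 3]{Br}.
\item If $A_0$ is locally reflexive, then the GNS von Neumann algebra of every amenable trace is injective \cite[Theorems 3.2.2 and 4.3.3]{Br}.
\end{itemize}
We also use that local reflexivity passes to $C^*$-subalgebras and unitizations \cite{EH}.

\subsection{\bf Construction of the factor}

The group $\Gamma:=\langle a,b\mid a^3=b^3=1\rangle$ is nonamenable and residually finite. Choose finite quotients $\Gamma_n$ whose kernels decrease to the trivial group. Embed $\prod_nL\Gamma_n$ unitally in the hyperfinite $\rm II_1$ factor $R$, and let $u,v\in R$ be the images of $a,b$. Put $C:=C^*(u,v)$, and let $\kappa_n\colon C\to L\Gamma_n$ be the coordinate maps. We write $\tau$ for all canonical traces. The traces $\tau\circ\kappa_n$ converge on the words in $u,v$, hence weak$^*$ on $C$. The GNS representation of the limit is a $*$-homomorphism $\kappa\colon C\to L\Gamma$ with $\kappa(u)=\lambda_a$ and $\kappa(v)=\lambda_b$. Thus $\tau\circ\kappa_n\to\tau\circ\kappa$.

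For each pair $e=\{\alpha,\beta\}$ with $\alpha<\beta<\omega_2$, take a copy $R_e$ of $R$. Let $u_{\alpha\beta}$ and $u_{\beta\alpha}$ be the copies of $u$ and $v$ in $R_e$. For each $\alpha<\omega_2$, take a copy $\M_3^{(\alpha)}$ of $\M_3$, with diagonal minimal projections $p_{\alpha,i}$ $(i\in\mathbb Z/3\mathbb Z)$ and the cyclic permutation matrix $c_\alpha$ satisfying $c_\alpha p_{\alpha,i}c_\alpha^*=p_{\alpha,i+1}$. For a finite set $F\subset\omega_2$ with $|F|\geq2$, put
\[
M_F:=\overline{\bigotimes_{e\subset F}}R_e\otimes\bigotimes_{\alpha\in F}\M_3^{(\alpha)},\qquad x_\alpha^F:=c_\alpha\prod_{\beta\in F\setminus\{\alpha\}}u_{\alpha\beta}\quad(\alpha\in F).
\]
Then $M_F\simeq R$, and it is generated by the $R_e$, the $p_{\alpha,i}$ and the unitaries $x_\alpha^F$, which have order $3$.

For $F\subset F'$, embed $M_F$ in $M_{F'}$ by the obvious inclusion followed by conjugation by the unitary
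\[
\prod_{\alpha\in F}\ \prod_{\beta\in F'\setminus F}\Big(\sum_ip_{\alpha,i}\,u_{\alpha\beta}^i\Big).
\]
The factors of this product commute, and the one indexed by $(\alpha,\beta)$ conjugates $c_\alpha$ to $c_\alpha u_{\alpha\beta}$. So the embedding fixes $R_e$ $(e\subset F)$ and $p_{\alpha,i}$, and sends $x_\alpha^F$ to $x_\alpha^{F'}$. These embeddings are therefore compatible, and they preserve the traces.

Let $M$ be the tracial von Neumann algebraic direct limit, and let $x_\alpha\in M$ be the common image of the $x_\alpha^F$. Being generated by a directed family of hyperfinite $\rm II_1$ factors, $M$ is an injective $\rm II_1$ factor. It is generated by $\aleph_2$ elements.

For $S\subset\omega_2$, let $M_S$ be the von Neumann algebra generated by the $R_e$ with $e\subset S$ and the $p_{\alpha,i},x_\alpha$ with $\alpha\in S$. Every element of $M$ is a $\|\cdot\|_2$-limit of a sequence in $\bigcup_FM_F$, so it belongs to $M_S$ for some countable $S$.

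\subsection{\bf Dense subalgebras of the factor}

\begin{Thm}\label{counter}
No $\sigma$-weakly dense $C^*$-subalgebra of $M$ is locally reflexive.
\end{Thm}
\begin{proof}
Suppose that $A$ is one. We may assume $1\in A$. For each $\alpha$, choose contractions $y_{\alpha,k}\in A$ with $\lim_k\|y_{\alpha,k}-x_\alpha\|_2=0$, and a countable set $S_\alpha$ such that $y_{\alpha,k}\in M_{S_\alpha}$ for all $k$. Choose $\beta\in\omega_2$ outside $\omega_1\cup\bigcup_{\alpha<\omega_1}S_\alpha$, which has cardinality $\aleph_1$. Then choose $\alpha\in\omega_1\setminus S_\beta$. Thus
\[
\alpha<\beta,\qquad\beta\notin S_\alpha,\qquad\alpha\notin S_\beta.
\]

Put $e:=\{\alpha,\beta\}$, identify $R_e$ with $R$, and let $M^0:=R_e'\cap M$. This is a finite injective von Neumann algebra. It contains all the listed generators of $M$ other than $R_e$, $x_\alpha$ and $x_\beta$. It also contains $x_\alpha^0:=u^*x_\alpha$ and $x_\beta^0:=v^*x_\beta$, whose cubes are $1$. Hence
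\[
M=R\vt M^0,\qquad x_\alpha=u\otimes x_\alpha^0,\qquad x_\beta=v\otimes x_\beta^0.
\]
Since $C^*(u)$ and $C^*(v)$ are finite dimensional, $C^*(u)\otimes M^0$ and $C^*(v)\otimes M^0$ are von Neumann algebras. Inspecting generators, we get
\[
M_{S_\alpha}\subset C^*(u)\otimes M^0,\qquad M_{S_\beta}\subset C^*(v)\otimes M^0.
\]
So the locally reflexive algebra $A_0:=C^*(1,y_{\alpha,k},y_{\beta,k}\mid k\in\mathbb N)\subset A$ is contained in the minimal tensor product $C\otimes M^0$.

Each trace $\tau\circ(\kappa_n\otimes\id)$ on $A_0$ is amenable, because every von Neumann subalgebra of $L\Gamma_n\otimes M^0$ is injective. Their limit $\tau\circ(\kappa\otimes\id)$ is therefore amenable. By local reflexivity,
\[
N:=(\kappa\otimes\id)(A_0)''\subset L\Gamma\vt M^0
\]
is injective.

On the other hand, $\kappa\otimes\id$ is normal on $C^*(u)\otimes M^0$ and on $C^*(v)\otimes M^0$. Letting $k\to\infty$, we find that $N$ contains $\lambda_a\otimes x_\alpha^0$ and $\lambda_b\otimes x_\beta^0$. These unitaries define a representation of $\Gamma$ of the form $g\mapsto\lambda_g\otimes w_g$, whose trace vanishes for $g\neq1$. So the finite injective algebra $N$ contains a copy of $L\Gamma$. This contradicts the nonamenability of $\Gamma$.
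\end{proof}

This proves Theorem \ref{B}. Note that every finite subset of $M$ is approximated in $\|\cdot\|_2$ by a matrix subalgebra, and yet $M$ is not generated by any directed family of finite dimensional subalgebras.

\section{\bf Application to Condition (AO)}\label{secAO}

In this section, $M\subset\B(H)$ has separable predual and is in standard form, with modular conjugation $J$. We write $x^\circ:=Jx^*J\in M'$ for $x\in M$, and fix a faithful normal state $\omega$.

\subsection{\bf Biexactness and condition (AO)}

For a unital $\sigma$-weakly dense $C^*$-subalgebra $A\subset M$, consider the $*$-homomorphism
\[
\nu\colon A\odot A^\circ\to\B(H)/\K(H),\qquad a\otimes b^\circ\mapsto ab^\circ+\K(H).
\]
If $A$ is locally reflexive and $\nu$ is min-continuous, then $M$ satisfies \emph{condition} (AO) \cite{Oz1}. \emph{Condition} $\rm(AO)^+$ \cite{Is2} asks moreover for a u.c.p.\ lift $A\otimes A^\circ\to\B(H)$ of $\nu$. The \emph{strong condition} (AO) \cite{HI} asks for an exact $A$ and a nuclear $C^*$-algebra $\mathcal C$ with $A\subset\mathcal C\subset\B(H)$ and $[\mathcal C,A^\circ]\subset\K(H)$.

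We recall biexactness from \cite{DP}. A functional $\varphi\in\B(H)^*$ is \emph{$M$-normal} if $x\mapsto\varphi(xT)$ and $x\mapsto\varphi(Tx)$ are normal on $M$ for every $T\in\B(H)$. These are the continuous functionals for Magajna's $M$-topology \cite[Proposition 3.3]{DP}. Let $\K^{\infty,1}(M)$ be the closure of $\K(H)$ under the $M$- and $M'$-topologies. A functional which is $M$-normal and $M'$-normal and vanishes on $\K(H)$ also vanishes on $\K^{\infty,1}(M)$. Put
\[
\mathbb S(M):=\{T\in\B(H)\mid[T,y]\in\K^{\infty,1}(M)\text{ for all }y\in M'\}.
\]
Then $M$ is \emph{biexact} if there are nets of u.c.p.\ maps $\phi_i\colon M\to\M_{n(i)}$ and $\psi_i\colon\M_{n(i)}\to\mathbb S(M)$ with $\psi_i\phi_i(x)\to x$ in the $M$-topology for all $x\in M$. We use the following results of \cite{DP}.
\begin{itemize}
\item Biexact algebras are weakly exact \cite[Theorem 5.1]{DP}. Biexactness passes to direct summands and to subalgebras with expectation.
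\item Biexact algebras are solid. In particular, a biexact algebra with diffuse center is injective.
\item The strong condition (AO) implies biexactness, and so does $\rm(AO)^+$ with $A$ exact.
\end{itemize}

We first express biexactness in a form suited to Lemma \ref{cut}.

\begin{Lem}\label{theta}
Let $M$ be biexact, $\mathcal F\subset M$ be a finite set of contractions, and $\eps>0$. Then there are a c.c.p.\ map $\theta\colon M\otimes M'\to\B(H)$ and a positive contraction $d\in M$ with $\omega(d)<\eps$ such that
\[
\|hh^\circ(\theta(a\otimes b^\circ)-ab^\circ)\|_\ess\leq\eps+2\|hd\|^{1/2}
\]
for all $a,b\in\mathcal F$ and all positive contractions $h\in M$.
\end{Lem}
\begin{proof}
We work in $\B(H)^{**}$. Let $p\in M^{**}$ and $p'\in(M')^{**}$ be the central projections supporting the normal functionals, and let $1-z$ be the unit of $\K(H)^{**}$. The projections $p,p',z$ commute with each other and with $M$ and $M'$. Put $q:=pp'z$. For $\varphi\in\B(H)^*$, the functional $T\mapsto\varphi(qTq)$ is $M$-normal and $M'$-normal and vanishes on $\K(H)$. Hence $q\K^{\infty,1}(M)q=0$. So $q\mathbb S(M)q$ lies in the von Neumann algebra $\mathcal V:=(M'q)'\cap q\B(H)^{**}q$, and $q\psi_i\phi_i(x)q\to qx$ weak$^*$ for $x\in M$.

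Fix $i$. Taking the square root of the Choi matrix of $q\psi_i(\cdot)q$, we can write
\[
q\psi_i(e_{kl})q=\sum_rv_{rk}^*v_{rl},\qquad v_{rk}\in\mathcal V,\qquad\sum_{r,k}v_{rk}^*v_{rk}=q.
\]
By Kaplansky's theorem, the column $(v_{rk})$ is a $\sigma$-strong$^*$ limit of contractive columns $(w_{rk})$ over $\B(H)$. The maps
\[
M\otimes M'\ni x\otimes y\longmapsto\sum_{r,k,l}\phi_i(x)_{kl}\,w_{rk}^*\,y\,w_{rl}\in\B(H)
\]
are c.c.p. Their values at $x\otimes y$ converge weak$^*$ to $q\psi_i\phi_i(x)qy$, because the $v_{rk}$ commute with $yq$. Letting $i$ vary, we obtain a net of c.c.p.\ maps $\theta_\lambda\colon M\otimes M'\to\B(H)$ with $\theta_\lambda(x\otimes y)\to qxy$ weak$^*$ in $\B(H)^{**}$.

After enlarging the index set, choose positive contractions $d_\lambda\in M$ and $k_\lambda\in\K(H)$ converging $\sigma$-strongly in $\B(H)^{**}$ to $1-p$ and $1-z$. Then $d_\lambda^\circ\to1-p'$ and $\omega(d_\lambda)\to0$. Since $1-q=(1-p)+(1-p')p+(1-z)pp'$, we have
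\[
\theta_\lambda(a\otimes b^\circ)-ab^\circ+\big(d_\lambda+d_\lambda^\circ(1-d_\lambda)+k_\lambda(1-d_\lambda)(1-d_\lambda^\circ)\big)ab^\circ\longrightarrow0
\]
in the weak topology of the Banach space $\B(H)$. By the Hahn--Banach theorem, some convex combination of these expressions has norm less than $\eps$ simultaneously for all $a,b\in\mathcal F$. We may assume that it involves only indices with $\omega(d_\lambda)<\eps$. Let $t_\lambda$ be its weights, and put $\theta:=\sum t_\lambda\theta_\lambda$ and $d:=\sum t_\lambda d_\lambda$.

For any contractions $Z_\lambda$, factoring as a row times a column gives
\[
\Big\|h\sum t_\lambda d_\lambda Z_\lambda\Big\|\leq\|hdh\|^{1/2}\leq\|hd\|^{1/2}.
\]
The same bound holds for $\|h^\circ\sum t_\lambda d_\lambda^\circ Z_\lambda\|$. As $h$ and $h^\circ$ commute and the $k_\lambda$ are compact, the lemma follows.
\end{proof}

\subsection{\bf A dense subalgebra homotopy equivalent to $\C$}

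\begin{Pro}\label{contr}
Let $M$ be diffuse and biexact. Then there is a unital separable exact $\sigma$-weakly dense $C^*$-subalgebra $A\subset M$ with the following properties.
\begin{itemize}
\item[$(1)$] $\id_A$ is homotopic, through unital $*$-endomorphisms, to a $*$-homomorphism onto $\C1$.
\item[$(2)$] $\nu$ is min-continuous and has a u.c.p.\ lift.
\end{itemize}
\end{Pro}
\begin{proof}
We run the construction in the proof of Theorem \ref{local} with $B=\C1$, without the letters $\mathbf b_k$, and with $\mathcal X$ dense in the unit ball of $M$. We keep its notation and impose three more conditions at each stage.

\medskip
\emph{Step 1: the additional conditions.} Put $\mathcal Y:=C([0,1]^2,\B(H))$ and $\mathcal K:=C([0,1]^2,\K(H))$. For $f,g\in D$, define $f\times g\in\mathcal Y$ by $(f\times g)(s,t):=f(s)g(t)^\circ$. Let $D^\circ$ be the algebra of the functions $g^\circ\colon t\mapsto g(t)^\circ$. With the $h$ and $N=N_j$ of stage $j$, and $G_k$ as in \eqref{Theta}, put
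\[
G_{kl}:=G_k\times G_l,\qquad R_j(\Phi):=\sum_{k,l=0}^NG_{kl}\,\Phi(k/N,l/N)\,G_{kl}\qquad(\Phi\in\mathcal Y).
\]
Then $R_j$ is u.c.p., $R_j(\mathcal K)\subset\mathcal K$, and $R_j(f\times g)=\Theta_jf\times\Theta_jg$.

Fix a dense sequence $(\Phi_k)$ in $\mathcal K$. Fix also a sequence $a_j\in P_j$ in which every element of $P$ with coefficients in $\mathbb Q+i\mathbb Q$ occurs infinitely often. Besides (a)--(c), we require the following.
\begin{itemize}
\item[(d)] There is a c.c.p.\ map $\theta_j\colon D\otimes D^\circ\to\mathcal Y$ such that, for $w,w'\in W_j$,
\[
\mathrm{dist}\big(\theta_j(\rho_j(w)\otimes\rho_j(w')^\circ)-R_j(\rho_j(w)\times\rho_j(w')),\ \mathcal K\big)\leq2^{-j}.
\]
\item[(e)] $\|R_j(\Phi)(1,1)-\Phi(1,1)\|\leq2^{-j}$ for $\Phi=R_{j-1}\cdots R_i(\Phi_k)$ with $i,k\leq j$. (For $i=j$ this means $\Phi=\Phi_k$.)
\item[(f)] There is a unit vector $\zeta_j\in H$ with $\|\pi_{j+1}(a_j)\zeta_j\|\geq\|\rho_j(a_j)\|-2^{-j}$. Moreover, $\|(\pi_{j+1}(a_i)-\pi_j(a_i))\zeta_i\|\leq2^{-j}$ for $i<j$.
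\end{itemize}

To arrange this, apply Lemma \ref{theta} to $\mathcal F=\pi_j(W_j)$ and $\eps=1/k$, obtaining $\theta^{(k)}$ and $d_k$. Then $(d_k)\in\mathcal N$. Choose $t_j\in[0,1]$ such that $x_0:=\rho_j(a_j)(t_j)$ has norm $\|\rho_j(a_j)\|$. Take $(h_n,S_n)$ satisfying all three parts of Lemma \ref{cut} for these data. As before, (a)--(c) hold with $h=h_n$ for all large $n$. We check that (d)--(f) do too.

For (d), put $\theta^{kl}:=\theta^{(k(n))}$ if $k,l\geq1$. If $k=0$ or $l=0$, let $\theta^{kl}$ be the multiplication map on $\C\otimes M'$ or $M\otimes\C$, respectively. Since $f(0)\in\C1$ for $f\in D$, the formula
\[
\theta_j(f\otimes g^\circ):=\sum_{k,l=0}^NG_{kl}\,\theta^{kl}\big(f(k/N)\otimes g(l/N)^\circ\big)\,G_{kl}
\]
defines a c.c.p.\ map. The difference appearing in (d) equals
\[
\sum_{k,l\geq1}(k/N)^{\deg w}(l/N)^{\deg w'}G_{kl}Z_nG_{kl},\qquad Z_n:=\theta^{(k(n))}(\pi_j(w)\otimes\pi_j(w')^\circ)-\pi_j(w)\pi_j(w')^\circ.
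\]
We have $\|Z_n\|\leq2$, and $\|h_nh_n^\circ Z_n\|_\ess\to0$ by Lemmas \ref{theta} and \ref{cut}(2). Approximating $g_k^{1/2}$ and $g_l^{1/2}$ by polynomials without constant term, we get $\mathrm{dist}(G_{kl}Z_n,\mathcal K)\to0$ for $k,l\geq1$. This gives (d).

Since $h_n\to1$ strongly, the self-adjoint contractions $G_{kl}(1,1)$ converge strongly to $\delta_{k,N}\delta_{l,N}$. The finitely many functions $\Phi$ in (e) have compact values, so (e) holds for large $n$. The strong convergence $h_n\to1$ also gives the second part of (f).

For the first part of (f), write $a_j=\sum_ma_{j,m}$ with $a_{j,m}$ homogeneous of degree $m$. By \eqref{words} and asymptotic commutation, $\pi_{j+1}(a_j)-\sum_m\pi_j(a_{j,m})h_n^m\to0$ in norm. Lemma \ref{cut}(3) then gives $\|\pi_{j+1}(a_j)\xi_n-x_0\xi_n\|\to0$ and $\|x_0\xi_n\|\to\|\rho_j(a_j)\|$. So we can take $\zeta_j:=\xi_n$.

Let $A$ be the resulting algebra. It is unital, separable, exact and $\sigma$-weakly dense.

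\medskip
\emph{Step 2: proof of $(1)$.} By (b), for each $a\in P$ there is a constant $c$ with $\|\rho_{j+1}(a)\|\leq\|\rho_j(a)\|+c2^{-j}$ for large $j$. Hence $\|\rho_j(a)\|$ converges, and its limit is $\|\rho(a)\|$. By (f),
\[
\|\pi(a_j)\|\geq\|\pi(a_j)\zeta_j\|\geq\|\rho_j(a_j)\|-2^{1-j}.
\]
It follows that $\|\pi(a)\|=\|\rho(a)\|$ for $a$ with rational coefficients, and hence for all $a\in P$. Thus the quotient map $\widetilde A\to A$ is an isomorphism, and we identify the two algebras.

For $t\in[0,1]$, let $\sigma_t$ be the endomorphism of $P$ given by $\mathbf y_k\mapsto t\mathbf y_k$. Since $\rho_j(\sigma_t(a))(s)=\rho_j(a)(st)$, we have $\|\rho(\sigma_t(a))\|\leq\|\rho(a)\|$. So the $\sigma_t$ induce unital $*$-endomorphisms of $A$. They depend point-norm continuously on $t$, and $\sigma_1=\id$, $\sigma_0(A)=\C1$.

\medskip
\emph{Step 3: proof of $(2)$.} Fix a free ultrafilter $\mathcal U$, and define u.c.p.\ maps $\Lambda_j\colon\mathcal Y\to\B(H)$ by the $\sigma$-weak limits
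\[
\Lambda_j(\Phi):=\lim_{m\to\mathcal U}(R_m\cdots R_j\Phi)(1,1).
\]
Then $\Lambda_j=\Lambda_{j+1}R_j$. By (e), the sequence defining $\Lambda_j(\Phi_k)$ converges in norm. Therefore $\Lambda_j(\mathcal K)\subset\K(H)$. By (b), for $w,w'\in W_j$ and $m\geq j$,
\[
\|R_m(\rho_m(w)\times\rho_m(w'))-\rho_{m+1}(w)\times\rho_{m+1}(w')\|\leq2^{1-m}.
\]
Since $\pi_m(w)\pi_m(w')^\circ\to\pi(w)\pi(w')^\circ$ strongly, we obtain
\begin{equation}\label{Lambda}
\|\Lambda_j(\rho_j(w)\times\rho_j(w'))-\pi(w)\pi(w')^\circ\|\leq2^{2-j}.
\end{equation}

Fix $i$ and $\eps>0$, and put $F:=\pi(P_i)\subset A=\widetilde A\subset X$. By Lemma \ref{limit}(2), there are c.c.\ maps $s_j\colon F\to D$ with $\|s_j(\pi(w))-\rho_j(w)\|\leq\eps$ for $w\in W_i$ and all large $j$. The maps $s_j^\circ\colon x^\circ\mapsto s_j(x)^\circ$ are also c.c. Put
\[
\theta':=\Lambda_{j+1}\circ\theta_j\circ(s_j\otimes s_j^\circ)\colon F\otimes F^\circ\to\B(H).
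\]
This map is c.c. By (d) and \eqref{Lambda}, for large $j$ and $w,w'\in W_i$,
\begin{equation}\label{approx}
\|\theta'(\pi(w)\otimes\pi(w')^\circ)-\pi(w)\pi(w')^\circ\|_\ess\leq2\eps+5\cdot2^{-j}=:\delta.
\end{equation}
Since $\delta$ can be made arbitrarily small, $\nu$ is contractive on $F\otimes F^\circ$. Since $i$ is arbitrary, $\nu$ is min-continuous.

By Wittstock's theorem, we can write $\theta'=V^*\sigma(\cdot)W$, where $\sigma$ is a unital representation of $A\otimes A^\circ$ and $V,W$ are contractions. Taking $w=w'=1$ in \eqref{approx} gives $\|V^*W-1\|_\ess\leq\delta$. Hence $\|(V-W)^*(V-W)\|_\ess\leq2\delta$. So the c.c.p.\ map $\theta'':=V^*\sigma(\cdot)V$ satisfies $\|\theta''(x)-\theta'(x)\|_\ess\leq\sqrt{2\delta}\,\|x\|$ on $F\otimes F^\circ$.

Thus $\nu$ is a point-norm limit of maps with c.c.p.\ lifts. As $A\otimes A^\circ$ is separable, $\nu$ itself has a c.c.p.\ lift $\theta$ by Arveson's lemma (\cite{Ar}, \cite[Appendix C]{BO}). For any state $\varphi$, the map $\theta+\varphi(\cdot)(1-\theta(1))$ is a u.c.p.\ lift.
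\end{proof}

\subsection{\bf The strong condition (AO)}

We need the following consequence of Voiculescu's theorem \cite{Vo1} and Kasparov's identification $\mathrm{Ext}(C)^{-1}\simeq KK^1(C,\C)$; see \cite[Sections 15 and 17]{Bl}.
\begin{itemize}
\item Let $C$ be a separable unital $C^*$-algebra with $KK^1(C,\C)=0$, and let $H$ be separable and infinite dimensional. Then any two unital injective $*$-homomorphisms $C\to\B(H)/\K(H)$ with c.c.p.\ lifts are conjugate by a unitary of $\B(H)/\K(H)$.
\end{itemize}

\begin{Thm}\label{AO}
For a von Neumann algebra $M$ with separable predual, the following are equivalent.
\begin{itemize}
\item[$(1)$] $M$ is biexact.
\item[$(2)$] $M$ satisfies the strong condition $\rm(AO)$.
\item[$(3)$] $M$ satisfies condition $\rm(AO)^+$ with an exact dense $C^*$-subalgebra.
\end{itemize}
\end{Thm}
\begin{proof}
The implications $(2)\Rightarrow(1)$ and $(3)\Rightarrow(1)$ are proved in \cite{DP}. Assume (1).

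Suppose first that $M$ is a diffuse factor, and take $A$ from Proposition \ref{contr}. Then (3) holds. We claim that $\nu$ is injective on $A\otimes A^\circ$. Otherwise, by Kirchberg's slice lemma \cite[Lemma 4.1.9]{Ro}, its kernel contains a nonzero elementary tensor $a\otimes b^\circ$. Passing to spectral projections, we find nonzero projections $e,f\in M$ such that $ef^\circ$ is compact. Since $M$ is a factor, $ef^\circ\neq0$. Then $eMe$ has a unital normal representation on the nonzero finite dimensional space $ef^\circ H$, which contradicts diffuseness.

By Proposition \ref{contr}(1), $A\otimes A^\circ$ is homotopy equivalent to $\C$, so $KK^1(A\otimes A^\circ,\C)=0$. Embed $A$ unitally in the Cuntz algebra $\mathcal O_2$ \cite{KP}. Choose a faithful unital representation of $\mathcal O_2\otimes A^\circ$ on $H$ whose range contains no nonzero compact operator, and let $\nu_0$ be its composition with the quotient map onto $\B(H)/\K(H)$. By the fact recalled above, there is a unitary $U\in\B(H)/\K(H)$ with $\nu=U\nu_0(\cdot)U^*$ on $A\otimes A^\circ$.

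Let $\mathcal C\subset\B(H)$ be the preimage of $U\nu_0(\mathcal O_2\otimes1)U^*$. It is an extension of $\mathcal O_2$ by $\K(H)$, hence nuclear. It contains $A$, and it commutes with $A^\circ$ modulo $\K(H)$. This proves (2).

In general, $M$ is the direct sum of a part with diffuse center and countably many factors, all of them biexact. The first part and the type I factors are injective. So $M=\prod_iM_i$, where each $M_i$ is injective or a diffuse biexact factor. Each $M_i$ has data $A_i,\mathcal C_i,\theta_i$ witnessing (2) and (3) on $L^2(M_i)$. Indeed, an injective $M_i$ is approximately finite dimensional, and we can take for $A_i=\mathcal C_i$ a dense unital AF algebra and for $\theta_i$ the multiplication map.

Put $A:=\C1+\bigoplus_iA_i$ and $\mathcal C:=\C1+\bigoplus_i\mathcal C_i$, using $c_0$-sums, and let $\theta(a\otimes b^\circ):=\bigoplus_i\theta_i(a_i\otimes b_i^\circ)$. Then $A$ is exact and dense, $\mathcal C$ is nuclear, and $\theta$ is u.c.p. For $a,b\in A$ and $c\in\mathcal C$, both $[c,b^\circ]$ and $\theta(a\otimes b^\circ)-ab^\circ$ are $c_0$-sums of compact operators, hence compact. So (2) and (3) hold.
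\end{proof}

This proves Theorem \ref{C}. Some countability assumption is necessary, since the factor of Theorem \ref{B} is injective, hence biexact, but has no dense locally reflexive $C^*$-subalgebra.

Houdayer and Isono \cite{HI} defined the class $\mathcal C_{\rm(AO)}$ by closing the class of algebras with separable predual and the strong condition (AO) under passage to subalgebras with expectation. Since biexactness passes to such subalgebras, Theorem \ref{AO} shows that taking this closure adds nothing.

\begin{Cor}
For von Neumann algebras with separable predual, the strong condition $\rm(AO)$ passes to subalgebras with expectation. The class $\mathcal C_{\rm(AO)}$ is exactly the class of biexact von Neumann algebras with separable predual.
\end{Cor}

\end{document}
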